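# Normal bundles of sufficiently positive embeddings are stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth complex projective variety, other than a curve of genus at most one. We prove that the normal bundle of $X$, embedded by a high power of an ample line bundle, is slope stable. The same holds for all higher conormal bundles. For curves this proves a 1992 conjecture of Ein and Lazarsfeld, with a bound linear in the genus.

## 1. Introduction

We work over $\mathbb C$. For a line bundle $L$ on a smooth projective variety $X$, let $J^kL$ be its bundle of $k$-jets, and put
$$R^k(L)=\ker\big(H^0(X,L)\otimes\mathcal O_X\to J^kL\big).$$
Thus $R^0(L)$ is the syzygy bundle. If $L$ is very ample, then $R^1(L)=N^\vee\otimes L$, where $N$ is the normal bundle of $X\subset\mathbb PH^0(L)$. The problem is whether these bundles are stable when $L$ is sufficiently positive.

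For curves, Ein and Lazarsfeld [EL, Conjecture 4.2] conjectured that $R^k(L)$ is semistable once $\deg L$ exceeds a bound depending only on $k$ and the genus $g$.

### Previous results

These are the best results I know. They are quoted from memory, without a literature search.

* For $k=0$, stability is due to Ein–Lazarsfeld [EL] for curves, Ein–Lazarsfeld–Mustopa [ELM] for surfaces, and Rekuski [Re] in all dimensions.
* For $k\ge1$, semistability is known on rational curves and on elliptic curves [EL]. On an arbitrary curve, Ein–Niu [EN] proved it in the single degree $(k^2+2k+2)g+k$.
* For *general* curves, (semi)stability of the normal bundle is known in various ranges. See Coskun–Larson–Vogt [CLV] for space curves and canonical curves, and Coskun–Smith [CS].
* In higher dimension, Shang [Sh] proved semistability of the normal bundles of Veronese varieties.

### New results

**Theorem A.** *Let $C$ be any smooth projective curve of genus $g\ge2$, and let $k\ge0$. Then $R^k(L)$ is stable for every line bundle $L$ with*
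$$\deg L\ge 3(k^2+2k+2)g+k-1 .$$
*In particular, every smooth linearly normal curve of genus $g\geq2$ and degree at least $15g$ has stable normal bundle.*

This proves the Ein–Lazarsfeld conjecture, with stability in place of semistability. The bound $15g$ cannot be lowered to $4g$ (Remark 4.1).

**Theorem B.** *Let $X$ be any smooth projective variety of dimension $n\ge2$. Let $A$ be an ample line bundle, $P$ any line bundle, and $k\ge0$. Then $R^k(P+dA)$ is slope stable with respect to $A$ for all $d\gg0$. In particular, so is the normal bundle of $X\subset \mathbb PH^0(P+dA)$.*

### Method and credit

The starting point is the idea of Fulger and Murayama [FM, Theorem 3.7 and Proposition 3.13] that slopes of direct images from $C\times C$ correspond to nef classes on $C\times C$. They use semistability as an input, in order to study the nef cone. They cite the Ein–Lazarsfeld conjecture in a footnote and reformulate semistability in their §5.3, but they do not take up the problem of fixed $k$ and large degree, or normal bundles in higher dimension.

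We run their correspondence backwards, and confine all slopes of $R^k(L)$ to a very short interval (§2). Restricting to inflection divisors then gives stability on curves (§§3–4). In higher dimension we apply the slope bounds to complete intersection curves whose degree grows with $d$ (§§5–6).

Testing a bundle against line bundles of degree $g-1$ goes back to Raynaud. Restricting syzygy bundles to curves through a point appears in [ELM]. Lemma 5.2 uses differentiation in a parameter, as in work of Ein–Küchle–Lazarsfeld. Lemma 5.3 uses Castelnuovo's counting method.

### Tools

Besides standard facts, we use the following.

**(VR)** (Vojta [V], Rabindranath [Ra, Proposition 3.2]; see [FM, Remark 3.3].) Let $C$ have genus $g\ge1$. Let $f_1,f_2$ be the fibre classes of the projections $p,q:C\times C\to C$, let $\Delta$ be the diagonal, and put $\pi=f_1+f_2-[\Delta]$. For every $u>0$, the class
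$$\big(g/u+(g-1)u\big)f_1+uf_2+\pi$$
is nef.

**(GP)** ([ACGH, III.1].) A general hyperplane section of an integral nondegenerate curve in $\mathbb P^\rho$, $\rho\ge2$, is reduced, and any $\rho$ of its points are linearly independent. The monodromy on its points is the full symmetric group.

For a coherent sheaf $G$ on a curve we write $e(G)=-\deg G$.

## 2. Slopes from nef classes

Let $C$ have genus $g\ge1$ and fix $o\in C$. Put
$$m=k+1,\qquad M=m^2g,\qquad \ell=\deg L-m,$$
$$\mathcal L=p^*L\otimes\mathcal O(-m\Delta)\otimes q^*\mathcal O(mo),\qquad V(L)=q_*\mathcal L=R^k(L)(mo).$$
The class of $\mathcal L$ is $\ell f_1+m\pi$, and we have $\pi\cdot f_i=0$ and $\pi^2=-2g$. For $\ell\ge2g-1$, Grothendieck–Riemann–Roch gives
$$\operatorname{rk}V(L)=\ell+1-g,\qquad e(V(L))=M .$$

Restriction to $\{x\}\times C$ gives an evaluation map
$$V(L)\to P_x:=\mathcal O_C(mo-mx).$$
Evaluation at any $\ell+1$ distinct points is injective.

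**Proposition 2.1.** *Suppose $\ell\ge M+3g-3$. Every subsheaf $G$ and every quotient sheaf $Q$ of $V(L)$ satisfy*
$$\ell\, e(G)\ge M\operatorname{rk}G,\qquad (\ell-3g+3)\,e(Q)\le M\operatorname{rk}Q .$$

*Proof.* For the first inequality we may take $G$ semistable of maximal slope $-t$. We must show $t\ge M/\ell$. Since $\ell\ge M$, we may assume $t<1$.

The image of $q^*G\to\mathcal L$ is $\mathcal L(-Z)\otimes\mathcal I$, where $Z$ is an effective divisor and $\mathcal I$ has finite colength. On the normalization of any irreducible curve in $C\times C$, the pullback of $G$ is semistable and maps nontrivially to $\mathcal L(-Z)$. Hence
$$\Xi=c_1(\mathcal L)-Z+tf_2$$
is nef.

Now $0\le\Xi\cdot f_1=t-Z\cdot f_1$, and $Z\cdot f_1$ is a nonnegative integer. So $t\ge0$ and $Z\cdot f_1=0$. Therefore $Z\equiv zf_1$ with $z\ge0$, and
$$0\le\Xi^2=2t(\ell-z)-2M\le 2t\ell-2M .$$

For the second inequality put $t_0=M/(\ell-3g+3)\le1$ and $\mathcal N=\mathcal L\otimes p^*K_C^{-1}$. We have
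$$M/t_0+(g-1)t_0\le\ell-2g+2,$$
so (VR) with $u=t_0/m$ shows that $c_1(\mathcal N)+t_0f_2$ is nef. As $\mathcal N$ is $q$-ample, $c_1(\mathcal N)+tf_2$ is ample for every $t>t_0$.

If the inequality fails, then $V(L)$ has a stable quotient bundle $Q$ of slope $-t<-t_0$. By the Narasimhan–Seshadri theorem, $Q$ has a projectively flat Hermitian metric. Hence $\mathcal N\otimes q^*Q^\vee$ has a metric whose curvature is a Kähler form times the identity. Nakano vanishing gives
$$0=H^1(K_{C\times C}\otimes\mathcal N\otimes q^*Q^\vee)=H^1(C,V(L)\otimes Q^\vee\otimes K_C)=\operatorname{Hom}(V(L),Q)^\vee ,$$
a contradiction. ∎

For $g=1$ this recovers semistability in large degree. For $g=0$, $R^k(L)$ is a direct sum of copies of $\mathcal O(-m)$.

## 3. Inflection divisors

Let $g\ge2$, and let $C_j$ denote the $j$-th symmetric product. A general $\eta\in\operatorname{Pic}^{g-1+m}(C)$ has $h^0(\eta)=m$. The Wronskian of its sections vanishes on a divisor
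$$D_\eta\in\big|m\eta+\tbinom m2K_C\big|,\qquad \deg D_\eta=M. \tag{3.1}$$
This is the pullback of the theta divisor under $x\mapsto\eta(-mx)$. By Kleiman transversality, for general $\eta$ it is reduced, and $h^0(\eta(-mx))=1$ at each of its points. Thus $D_\eta$ is identified with the fibre over $\eta$ of
$$\Psi:C\times C_{g-1}\to\operatorname{Pic}^{g-1+m}(C),\qquad (x,E)\mapsto \mathcal O(mx+E).$$
The monodromy group $\Gamma$ of $\Psi$ acts transitively on $D_\eta$, because the source is irreducible.

**Lemma 3.1.** *For general $\eta$ there is a set $S\subset D_\eta$ of $g$ points such that:*

1. *$\Gamma$ contains every permutation of $D_\eta$ supported on $S$;*
2. *the points of $S$, as local functions of $\eta$, define a local isomorphism to $C^g$.*

*Proof.* **Step 1: $\Gamma$ contains a transposition.** The annihilator of the image of $d\Psi$ at $(x,E)$ consists of the holomorphic forms $\omega$ with $\omega(x)=0$ and $\operatorname{div}\omega\ge E$.

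Consider the divisor $\mathcal R=\{(x,E):x\le E\}$. Take a very general point of it, with $E=p_1+\dots+p_{g-1}$ and $x=p_1$. The Jacobian determinant of $\Psi$ vanishes simply along $\mathcal R$, because $2p_1+p_2+\dots+p_{g-1}$ is nonspecial. The kernel of $d\Psi$ is spanned by
$$\partial_x-m\,\partial_{p_1}, \tag{3.2}$$
which is transverse to $\mathcal R$. So $\Psi$ is simply ramified there, and $\mathcal B=\Psi(\mathcal R)$ is a divisor. Its conormal line is spanned by the form $\omega$ vanishing on $E$. This form is very general, and in particular has simple zeros.

Let $(x',E')$ be any ramification point in the same fibre. By generality it lies on a ramification divisor dominating $\mathcal B$. By generic smoothness, the image of $d\Psi$ there is the tangent space of $\mathcal B$. Hence $\omega(x')=0$ and $E'\le\operatorname{div}\omega$. Thus
$$Z=(mx'+E')-(mx+E)$$
is a principal divisor supported on the zeros of $\omega$. We claim that its coefficient at $x$ is nonnegative. There are only countably many possible coefficient vectors, so the relation $Z\sim0$ persists as $\omega$ varies.

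* Suppose $C$ is not hyperelliptic. Write $Z=\sum n_iq_i$, summing over the zeros of $\omega$. By (GP) we may transpose $q_i$ and $q_j$, which gives $(n_i-n_j)(q_i-q_j)\sim0$. The pair $(q_i,q_j)$ is very general, so $n_i=n_j$. Since $\deg Z=0$, we get $Z=0$.
* Suppose $C$ has a hyperelliptic involution $\iota$. The zeros of $\omega$ are the points $p_i$ and $\iota p_i$. The $p_i$ vary independently and the class of $p_i+\iota p_i$ is constant, so $Z$ has equal coefficients at $p_i$ and $\iota p_i$. Its coefficient at $\iota x$ is nonnegative, since $\iota x$ does not occur in $mx+E$.

This proves the claim, so $mx'+E'\ge(m+1)x$. As $E'$ is reduced, $x'=x$. Then $E'\sim E$, and so $E'=E$. The fibre therefore has exactly one ramification point, and a small loop around $\mathcal B$ acts as a transposition.

**Step 2: choice of $S$.** Call two points of $D_\eta$ equivalent if they are equal or their transposition lies in $\Gamma$. This is a $\Gamma$-invariant equivalence relation, and $\Gamma$ contains the symmetric group of each class.

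Send a general $(x,E)$ to the divisor class of the sum of the points of $D_{\Psi(x,E)}$ equivalent to $x$. This is a rational map from a smooth variety to a component of $\operatorname{Pic}(C)$, so it extends to a morphism $\tau$. The Albanese variety of $C\times C_{g-1}$ is $\operatorname{Jac}(C)^2$. After choosing origins, we can therefore write
$$\tau(x,E)=\alpha(x)+\beta(E)+\text{const},\qquad \alpha,\beta\in\operatorname{End}(\operatorname{Jac}C).$$

The two sheets meeting along $\mathcal R$ are equivalent by Step 1. So $\tau$ is invariant under the local involution exchanging them, and $d\tau$ kills (3.2). The tangent directions of $C$ span the tangent space of its Jacobian, so $\alpha=m\beta$. Thus $\tau=\beta\circ\Psi+\text{const}$.

If there are $c$ equivalence classes, summing over them gives $[D_\eta]=c\beta(\eta)+\text{const}$. By (3.1), $c\beta=m$, so $\beta$ is an isogeny. Hence the differentials of the points of a single class, as local functions of $\eta$, span the cotangent space. Take for $S$ any $g$ of these points with independent differentials. ∎

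## 4. Proof of Theorem A

The hypothesis says that
$$\ell-M-3g+3>2M. \tag{4.1}$$
Put $V=V(L)$ and $r=\ell+1-g$. Suppose $V$ is not stable. Then it has a subbundle $F$ of rank $s$, with $0<s<r$, such that $e=e(F)$ satisfies
$$er\le Ms. \tag{4.2}$$
In particular $e<M$.

For general $\eta$ there is an exact sequence
$$0\to V(L-D_\eta)\to V\to\bigoplus_{x\in D_\eta}P_x\to0 .$$
Let $G_\eta$ be the image of $F$ in the last term. Put $\rho=\operatorname{rk}G_\eta$ and $\varepsilon=e(G_\eta)\ge0$.

Call $I\subset D_\eta$ a *basis* if $G_\eta\to\bigoplus_{x\in I}P_x$ is generically an isomorphism. These are the bases of a configuration of vectors in the dual of the generic fibre of $G_\eta$.

Generic surjectivity of $F\to\bigoplus P_{x_i}$ is an open condition on the tuple $(x_i)$. So on a dense open set of $\eta$, the rank $\rho$ is constant and the set of bases is locally constant, hence $\Gamma$-invariant. We work on this open set. Evaluation of $F$ at a general point is nonzero, so $\rho>0$.

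**Step 1: $\rho\le e$.** Let $\xi=\eta(-mo)$. It has degree $g-1$, and $P_x\otimes\xi=\eta(-mx)$. Evaluating at $\ell+1$ points outside $D_\eta$ shows that $H^0(F\otimes\xi)=0$. By Riemann–Roch, $h^1(F\otimes\xi)=e$.

For a basis $I$, the map $F\to\bigoplus_{x\in I}P_x$ has torsion cokernel. Hence $H^1(F\otimes\xi)$ surjects onto $\bigoplus_{x\in I}H^1(\eta(-mx))\cong\mathbb C^\rho$. This gives
$$0<\rho\le e<M.$$

**Step 2: an upper bound for $\varepsilon$.** Apply Proposition 2.1 to $V'=V(L-D_\eta)$, for which $\ell$ is replaced by $\ell-M$. The subsheaf $K=F\cap V'$ has rank $s-\rho$ and $e(K)=e-\varepsilon$. Therefore
$$(\ell-M)(e-\varepsilon)\ge M(s-\rho)\ge er-M\rho .$$
Using Step 1 and $M\geq g-1$, we obtain
$$(\ell-M)\varepsilon\le(g-1)e-M(e-\rho)\le(g-1)\rho. \tag{4.3}$$

Put $e^*=M-e$ and $\rho^*=M-\rho$, so that $e^*\le\rho^*$. The quotient $V'/K$ has rank $r-s-\rho^*$ and $e(V'/K)=e^*+\varepsilon$. By (4.2), $M(r-s)\le e^*r$. Therefore
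$$(\ell-M-3g+3)(e^*+\varepsilon)\le e^*r-M\rho^*,$$
and so
$$(\ell-M-3g+3)\varepsilon\le(M+2g-2)e^*-M\rho^*\le(2g-2)\rho^*. \tag{4.4}$$
By (4.1), (4.3) and (4.4), every $\eta$ in our open set satisfies
$$\varepsilon<\frac{g-1}{M}\min(\rho,\rho^*). \tag{4.5}$$

**Step 3: two distant bases.** Take $S$ as in Lemma 3.1. As $\Gamma$ is transitive, the average of $|I\cap S|$ over a $\Gamma$-orbit of bases is $\theta=g\rho/M$. Any two bases are joined by a sequence of single exchanges. So both $\lfloor\theta\rfloor$ and $\lceil\theta\rceil$ occur as values of $|I\cap S|$.

We can therefore choose a basis $I$ for which $j=\min(|I\cap S|,|S\setminus I|)$ satisfies
$$j\ \ge\ \min\big(\theta,\,g-\theta,\,\lfloor g/2\rfloor\big)\ \ge\ \frac{g-1}{M}\min(\rho,\rho^*) .$$
By (4.5), $\varepsilon\le j-1$. By Lemma 3.1(1), exchanging $j$ points $x_1,\dots,x_j$ of $I\cap S$ with $j$ points $y_1,\dots,y_j$ of $S\setminus I$ gives another basis $I'$.

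**Step 4: contradiction.** Taking determinants shows that $(\det G_\eta)^{-1}\otimes\bigotimes_{x\in I}P_x$ is effective of degree $\varepsilon$. The same holds for $I'$. So the class
$$m\sum_{i=1}^j(x_i-y_i)$$
is a difference of two effective divisors of degree $j-1$. Such differences form a subvariety of $\operatorname{Jac}(C)$ of dimension at most $2j-2$.

As $\eta$ varies, the tuple $(x_i,y_i)$ fills an analytic open subset of $C^{2j}$, by Lemma 3.1(2). Since $2j\le g$, general $2j$ points impose independent conditions on $H^0(K_C)$. Hence the displayed class varies in dimension $2j$. This contradiction proves Theorem A. ∎

**Remark 4.1.** Let $C$ be hyperelliptic and $\deg L=4g$. The lines joining conjugate points form a rational ruled surface. On it $C$ is a bisection, with $C^2=4g+4$ by adjunction. So the normal bundle $N$ of $C$ contains a line bundle of degree $4g+4$. But
$$\mu(N)=4g+2+\frac{4g}{3g-1}<4g+4,$$
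so $N$ is unstable. Linear growth in $g$ is therefore the correct order for the normal bundle in Theorem A.

## 5. Filtering along a complete intersection curve

Let $\dim X=n\ge2$ and let $A$ be very ample. For sheaves on $X$ write $e(G)=-c_1(G)\cdot A^{n-1}$.

Assume that $L$ separates $k$-jets. Then $R=R^k(L)$ is a bundle with fibres $H^0(L\otimes\mathfrak m_y^{k+1})$. Let $F\subset R$ be saturated of rank $s>0$. It is a subbundle on an open set $X^\circ$ whose complement has codimension at least two.

Fix $h\ge2$, and take a general point of the irreducible variety
$$\Sigma=\{(y,\phi_1,\dots,\phi_{n-1}):\ y\in X,\ \phi_i\in H^0(hA),\ \phi_i(y)=0\}.$$
Then $B=\{\phi_1=\dots=\phi_{n-1}=0\}$ is a smooth connected curve in $X^\circ$. Put $L_j=(L-jhA)|_B$.

Order $\mathbb N^{n-1}$ first by total degree $|a|$ and then lexicographically. Let $a^+$ be the successor of $a$. Let $\mathcal I_a$ be the ideal generated by the monomials $\phi^c$ with $c\succeq a$. Then $\mathcal I_a/\mathcal I_{a^+}\cong\mathcal O_B(-|a|hA)$. So $H_a=H^0(L\otimes\mathcal I_a)$ has a leading coefficient map
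$$\operatorname{in}_a:H_a\to H^0(B,L_{|a|})$$
with kernel $H_{a^+}$. Define
$$U_a=\operatorname{in}_a(F_y\cap H_a),\qquad u_a=\dim U_a,\qquad \gamma_a=h^0(L_{|a|})-u_a .$$
We have $H_a=0$ once $\deg L_{|a|}<0$, and $\sum_a u_a=s$. We choose our point in a dense open subset of $\Sigma$ on which all the $u_a$ are constant.

**Lemma 5.1.** *We have*
$$h^{n-1}e(F)\ge\sum_{|a|\le k}(k+1-|a|)\,u_a. \tag{5.1}$$
*Suppose in addition that, for some $\epsilon\geq0$ and all $j\le k$:*

* *$H^0(X,L-jhA)\to H^0(B,L_j)$ is onto;*
* *$L_j$ separates $k$-jets;*
* *$\mu_{\min}(R^{k-j}(L_j))\ge-(1+\epsilon)(k+1-j)$.*

*Then*
$$h^{n-1}\big(e(R)-e(F)\big)\le(1+\epsilon)\sum_{|a|\le k}(k+1-|a|)\,\gamma_a. \tag{5.2}$$

*Proof.* Filter $F|_B\subset R|_B$ by intersecting with the bundles $H_a\otimes\mathcal O_B$. Call the graded pieces $\mathcal F_a\subset \mathcal R_a$. Since $u_a$ is unchanged when $y$ moves in an open subset of $B$, we have $\operatorname{rk}\mathcal F_a=u_a$.

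For $|a|>k$, sections in $H_a$ vanish to order $k+1$ along $B$. So $\mathcal R_a=(H_a/H_{a^+})\otimes\mathcal O_B$ is trivial. In this range $e(\mathcal F_a)\ge0$ and $e(\mathcal R_a/\mathcal F_a)\le0$.

The ideals $\mathcal I_a$ also filter $(J^kL)|_B$. In local coordinates $(\phi_1,\dots,\phi_{n-1},z)$ one sees that the graded pieces are the jet bundles $J^{k-|a|}L_{|a|}$ on $B$, for $|a|\le k$. The jet map respects the filtrations, so
$$\mathcal R_a\subset R^{k-|a|}(L_{|a|})\qquad(|a|\le k). \tag{5.3}$$
As in §2, evaluation at sufficiently many points $x\in B$ embeds the right side in a sum of line bundles $\mathcal O_B(-(k+1-|a|)x)$. Hence $e(\mathcal F_a)\ge(k+1-|a|)u_a$. Summing gives (5.1).

Under the additional hypotheses, the jet map is onto on each graded piece. By the snake lemma, (5.3) is then an equality. For $|a|\le k$, the quotient $\mathcal R_a/\mathcal F_a$ has rank at most $\gamma_a$, so
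$$e(\mathcal R_a/\mathcal F_a)\le(1+\epsilon)(k+1-|a|)\gamma_a .$$
Summing gives (5.2). ∎

Let $\Lambda\subset H^0(B,hA|_B)$ be the image of $H^0(X,hA\otimes\mathfrak m_y)$. A product of spaces of sections will mean the span of the products.

**Lemma 5.2.** *For all $a,b\in\mathbb N^{n-1}$ we have $\Lambda^{|b|}\,U_{a+b}\subset U_a$.*

*Proof.* It suffices to treat the case where $b$ is the $i$-th unit vector. Take $\lambda\in H^0(hA\otimes\mathfrak m_y)$. Replace $\phi_i$ by $\phi_i+t\lambda$, keeping $y$ and the other $\phi_j$ fixed.

For small $t$, the subspaces $F_y\cap H_{a+b}(t)$ of $F_y$ have constant dimension, and they are cut out by linear equations holomorphic in $t$. So any $\sigma\in F_y\cap H_{a+b}$ extends to a holomorphic family $\sigma(t)\in F_y\cap H_{a+b}(t)$.

Trivialize the line bundles near $y$, and expand in the coordinates $(\phi(t),z)$:
$$\sigma(t)=\sum_{c\succeq a+b}\sigma_c(z,t)\,\phi(t)^c .$$
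The derivative $\sigma'(0)$ lies in $F_y$, and near $y$ we have
$$\sigma'(0)\equiv(a_i+1)\,\lambda\,\sigma_{a+b}(z,0)\,\phi^a \pmod{\mathcal I_{a^+}}.$$
Leading coefficients are sections of line bundles on the connected curve $B$, so they are determined by their germs at $y$. Hence $\sigma'(0)\in H_a$, and $\operatorname{in}_a\sigma'(0)=(a_i+1)\lambda\operatorname{in}_{a+b}\sigma$. ∎

We record the properties of $\Lambda$. Restriction $H^0(X,iA)\to H^0(B,iA|_B)$ is injective for $i<h$, because $(i-jh)A|_B$ has negative degree for all $j\ge1$. Also $\Lambda$ contains $\lambda_0\cdot H^0((h-1)A)|_B$, where $\lambda_0$ is a nonzero section of $A$ vanishing at $y$. So, after its simple base point $y$ is removed, $\Lambda$ is base point free and maps $B$ birationally onto its image. Its degree $\nu$ and its dimension satisfy
$$\nu=h^nA^n-1,\qquad \dim\Lambda\ge h^0(X,(h-1)A)\ge3. \tag{5.4}$$

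**Lemma 5.3.** *Let $\Lambda$ be a base point free space of sections of degree $\nu$ on a smooth projective curve $B$, mapping $B$ birationally onto its image. Let $\kappa$ be a positive integer with $\kappa(\dim\Lambda-2)\ge\nu$. Let $U$ be a space of sections of any line bundle on $B$, with $\dim U\ge\kappa\nu$. Then*
$$\dim (U\Lambda^j)\ge\dim U+j\nu\qquad\text{for all } j\ge2\kappa .$$

*Proof.* Let $D$ be a general divisor of $\Lambda$, and let $x\in D$. By (GP), for any $\dim\Lambda-2$ or fewer other points of $D$, some section in $\Lambda$ vanishes at those points and not at $x$. Taking products, $\Lambda^i$ surjects onto the sections over $D$ for $i\ge\kappa$. The kernel contains a copy of $\Lambda^{i-1}$. Hence
$$\rho:=\dim\Lambda^j-1\ge(j-\kappa+1)\nu\ge\kappa\nu .$$

Now let $D'$ be a general divisor of $\Lambda^j$. It has $j\nu\geq\rho$ points. By (GP), any $\rho$ of them impose independent conditions on $\Lambda^j$, and so determine $D'$.

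The tuples in $B^\rho$ whose first $\kappa\nu$ entries fail to impose independent conditions on $U$ form a set of dimension less than $\rho$. Since $D'$ moves in dimension $\rho$, any $\kappa\nu$ points of a general $D'$ impose independent conditions on $U$.

Given $x\in D'$, choose a section in $U$ that vanishes at $\kappa\nu-1$ other points of $D'$ and not at $x$. Choose a section in $\Lambda^j$ that vanishes at the remaining $(j-\kappa)\nu\le\rho-1$ points and not at $x$. These products show that $U\Lambda^j$ surjects onto the sections over $D'$. The kernel contains a copy of $U$. ∎

## 6. Proof of Theorem B

Replacing $A$ by a multiple, and $P$ by finitely many bundles $P+iA$, we may assume that $A$ is very ample. Put $L=P+dA$, $R=R^k(L)$, $v=A^n$, and
$$N=\binom{n+k}{n}=\sum_{a\in\mathbb N^{n-1},\ |a|\le k}(k+1-|a|).$$
As $d\to\infty$,
$$r:=\operatorname{rk}R=h^0(L)-N\sim \frac{vd^n}{n!},\qquad e(R)=Nvd+O(1). \tag{6.1}$$

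Suppose that for infinitely many $d$ there is a saturated $F\subset R$ of rank $s$, with $0<s<r$, such that
$$e(F)\le\frac sr\,e(R). \tag{6.2}$$
Pass to a subsequence along which $s/r\to w\in[0,1]$. We exclude in turn $w=0$, $0<w<1$, and $w=1$.

**Step 1: $w>0$.** Use §5 with $h=2$. Comparing orders of vanishing at a point shows that $\dim (U\Lambda)\ge\dim U+1$ for $U\ne0$. By Lemma 5.2, $u_a\le u_0-|a|$ whenever $u_a>0$. Hence $s=\sum u_a\le u_0^n$. By (5.1), (6.1) and (6.2),
$$s^{1/n}\le u_0\le2^{n-1}e(F)=O(s/d^{n-1}).$$
So $s/d^n$ is bounded below by a positive constant, and $w>0$.

**Step 2: $w=1$.** From now on use §5 with
$$h=\lfloor d^{2/3}\rfloor,\qquad T=d/h .$$
Then $T\to\infty$ and $T/h^{n-1}\to0$. With $\nu=vh^n-1$, we have
$$\deg L_j=(T-j)(\nu+1)+O(h^{n-1}),\qquad g(B)\sim\frac{n-1}2\,\nu,\qquad r\sim\frac{\nu T^n}{n!}. \tag{6.3}$$
In particular $u_a=0$ for $|a|>T+1$, and $u_a\le(1+o(1))\nu T$ uniformly in $a$.

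By (5.4), Lemma 5.3 applies with $\kappa=2\cdot n!$ for large $d$. Together with Lemma 5.2 it gives
$$u_{a+b}\le\max\big(\kappa\nu,\ u_a-|b|\nu\big)\qquad(|b|\ge2\kappa). \tag{6.4}$$

Pass to a further subsequence so that $u_a/(\nu T)\to t_a\in[0,1]$ for each $a$ with $|a|\le k$. Fix such an $a$. Among the $O(T^{n-1})$ indices of total degree at most $T+1$, only $O(T^{n-2})$ are not of the form $a+b$ with $|b|\ge2\kappa$. Hence (6.4) gives
$$s\le\sum_{b\in\mathbb N^{n-1}}\max(0,u_a-|b|\nu)+O(\nu T^{n-1})=\frac{\nu T^n}{n!}\big(t_a^n+o(1)\big).$$
Thus $t_a\ge w^{1/n}$. Now (5.1) gives
$$e(F)\ge Nvd\,\big(w^{1/n}-o(1)\big).$$
On the other hand, (6.2) gives $e(F)\le Nvd\,(w+o(1))$. So $w^{1/n}\le w$. Since $w>0$ and $n\ge2$, we conclude that $w=1$, and that $t_a=1$ for all $|a|\le k$.

**Step 3: $w=1$ is impossible.** Put $c=r-s$ and $\delta=e(R)-e(F)$. By (6.1) and (6.2),
$$\delta\ge \frac{c\,e(R)}{r}=(1+o(1))\,\frac{N\,n!\,c}{d^{n-1}} . \tag{6.5}$$
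In particular $\delta$ is a positive integer.

Fix $\theta\in(0,1)$ with $n\theta^{n-1}>1$. For large $d$ and all $j\le\theta T+k$, the bundle $L_j$ is nonspecial and separates $k$-jets, by (6.3). Also $H^0(X,L-jhA)\to H^0(B,L_j)$ is onto. This follows from the Koszul complex of $B$ and Serre vanishing, since $d-(j+n-1)h\to\infty$ uniformly in this range. Consequently $\operatorname{in}_a$ is onto for $|a|\le\theta T+k$.

Fix $a$ with $|a|\le k$, and let $2\kappa\le|b|\le\theta T$. Since $t_a=1$, we have $u_a-|b|\nu\ge\kappa\nu$ for large $d$. So (6.4) gives $u_{a+b}\le u_a-|b|\nu$. By Riemann–Roch,
$$h^0(L_{|a|+|b|})=h^0(L_{|a|})-|b|(\nu+1).$$
It follows that
$$\gamma_{a+b}\ge\gamma_a-|b|\ge\gamma_a-T .$$

The sum of these $\gamma_{a+b}$ is at most the codimension of $F_y$ in $H^0(L)$, which is $c+N$. The number of indices $b$ is asymptotic to $(\theta T)^{n-1}/(n-1)!$. Therefore
$$\gamma_a\le T+(1+o(1))\frac{(n-1)!\,(c+N)}{(\theta T)^{n-1}}\qquad(|a|\le k). \tag{6.6}$$

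For $j\le k$ we have $\deg L_j/g(B)\to\infty$. Proposition 2.1, applied to $B$, gives
$$\mu_{\min}\big(R^{k-j}(L_j)\big)\ge-(k+1-j)-o(1).$$
So (5.2) holds with $\epsilon=o(1)$. Substituting (6.6), and using $T/h^{n-1}\to0$ and then (6.5), we obtain
$$\delta\le o(1)+(1+o(1))\frac{N\,(n-1)!\,c}{\theta^{n-1}d^{n-1}}\le o(1)+\frac{1+o(1)}{n\theta^{n-1}}\,\delta .$$
This is impossible, because $\delta\ge1$ and $n\theta^{n-1}>1$. Theorem B follows. ∎

## References

* **[ACGH]** E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, *Geometry of Algebraic Curves I*, Springer, 1985.
* **[CLV]** I. Coskun, E. Larson, I. Vogt, *Stability of normal bundles of space curves*, Algebra Number Theory 16 (2022); and *The normal bundle of a general canonical curve of genus at least 7 is semistable*.
* **[CS]** I. Coskun, G. Smith, *Stability of normal bundles of Brill–Noether curves*.
* **[EL]** L. Ein, R. Lazarsfeld, *Stability and restrictions of Picard bundles, with an application to the normal bundles of elliptic curves*, LMS Lecture Note Ser. 179 (1992), 149–156.
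* **[ELM]** L. Ein, R. Lazarsfeld, Y. Mustopa, *Stability of syzygy bundles on an algebraic surface*, Math. Res. Lett. 20 (2013).
* **[EN]** L. Ein, W. Niu, *Interpolation for curves of large degree*, Asian J. Math. 22 (2018), 307–316.
* **[FM]** M. Fulger, T. Murayama, *New constructions of nef classes on self-products of curves*, arXiv, January 2021.
* **[Ra]** A. Rabindranath, *Some surfaces with non-polyhedral nef cones*, Proc. Amer. Math. Soc. 147 (2019), 15–20.
* **[Re]** N. Rekuski, *Stability of kernel sheaves associated to rank one torsion-free sheaves*.
* **[Sh]** R. Shang, *Slope semistability of Veronese normal bundles*.
* **[V]** P. Vojta, *Mordell's conjecture over function fields*, Invent. Math. 98 (1989), 115–138.
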